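# Every successor cardinal can be measurable

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an almost huge cardinal we construct a model of ZF in which every successor cardinal is measurable. From infinitely many supercompact cardinals we construct a model of ZF + DC in which every $\aleph_n$, $1\le n<\omega$, is supercompact.

## 1. Introduction

Cardinals are infinite and well-ordered. An uncountable cardinal $\delta$ is *measurable* if it carries a nonprincipal $\delta$-complete ultrafilter. It is *supercompact* if, for every ordinal $\theta\ge\delta$, there is a normal, fine, $\delta$-complete ultrafilter on $P_\delta(\theta)$. Without choice, successor cardinals can be measurable. We ask whether all of them can be measurable at once.

**Previous results.** Jech and Takeuti showed that $\aleph_1$ can be measurable. Both $\aleph_1$ and $\aleph_2$ are measurable under AD, and this can also be forced [AH]. Kechris obtained three consecutive measurable cardinals from AD (see [AJL]). Building on Gitik [Gi], Apter obtained a model in which all successor cardinals are Ramsey [A1], and one in which the measurable cardinals are exactly the successors of singular cardinals [A2].

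The strongest result I know is due to Goldberg and Sargsyan [GS]. Answering a question of Henle, Mathias and Woodin [HMW], they obtain infinitely many consecutive measurable cardinals from a Woodin limit of Woodin cardinals. Let $\Theta(X)$ be the supremum of the ordinals onto which $X$ maps. They show that in a minimal Nairian model, $\Theta(V_\alpha)$ is measurable for every infinite $\alpha$. Most of these cardinals $\delta$ also have the extension property for $\delta$-complete filters on ordinals.

This does not cover all successor cardinals, or even a tail of them. In that model $\aleph_3$ is singular. Moreover, [GS] leaves open the value of $\Theta(V_{\alpha+1})$ when $\operatorname{cf}\alpha=\omega$, so there is a possible gap at every such stage.

**New results.**

**Theorem A.** *If ZFC + "there is an almost huge cardinal" is consistent, then so is ZF + "every successor cardinal is measurable".*

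**Theorem B.** *Assume ZFC and let $\kappa_0<\kappa_1<\cdots$ be supercompact. There is a symmetric extension satisfying ZF + DC in which, for every $n<\omega$, $\kappa_n=\aleph_{n+1}$ and $\kappa_n$ is supercompact.*

Our hypotheses are much stronger than that of [GS]. Theorem A does not assert DC or normality of the measures.

**Method.** Apter and Cody [AC] keep only the restrictions to ordinals $\gamma<\lambda$ of a supercompact Prikry sequence on $P_\kappa(\lambda)$. Isomorphisms that change stems show that every set of ordinals comes from one restriction. So $\lambda$ becomes $\kappa^+$ while keeping its ground-model properties. We apply this idea at all limit cardinals simultaneously, using Radin forcing as in [Gi].

The further difficulty is to keep $\lambda$ measurable while collapsing cardinals onto it. For Theorem A we add an ultrafilter together with the collapses. The amalgamation argument is an uncountable version of one used for ultrafilters on $\omega$ in Larson and Zapletal's balanced forcing [LZ]. For Theorem B, each collapse gets its own copy of Laver's preparation, and one master term serves all the copies.

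**Conventions.** "$\delta$-closed" refers to descending sequences of length less than $\delta$. We use standard facts about Easton iterations, lifting embeddings and symmetric extensions [J]. We also use the following fact, which holds because a nice $P$-name is a subset of $P\times\eta$.

$(*)$ If $Q$ adds no subsets of $P\times\eta$, then every subset of $\eta$ in a $P\times Q$-extension lies in the $P$-extension.

## 2. The ground model for Theorem A

Given an inaccessible $\kappa$, call a regular $\delta<\kappa$ *good* if every finite product of posets $\operatorname{Col}(\delta,\gamma)$, $\delta\le\gamma<\kappa$, forces that each proper $\delta$-complete filter on $\delta$ extends to a $\delta$-complete ultrafilter. The empty product is allowed. Thus $\omega$ is good, and uncountable good cardinals are measurable.

**Lemma 1.** *If $\kappa$ is almost huge, then in some forcing extension there are $\Lambda:\kappa\to\kappa$ and $j:V\to M$ with critical point $\kappa$ such that:*

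1. *each $\Lambda(\alpha)$ is an uncountable good cardinal above $\alpha$;*
2. *$M$ is closed under $2^\lambda$-sequences, where $\lambda=j(\Lambda)(\kappa)$.*

*Proof.* Let $j_0:V\to M_0$ witness almost hugeness. Then $\kappa$ is supercompact in $V_{j_0(\kappa)}$, so $V_\kappa$ has unboundedly many supercompact cardinals. Let $\Lambda(\alpha)$ be the least of them above $\alpha$, and put $\lambda=j_0(\Lambda)(\kappa)$.

By Laver [L], if $\delta$ is supercompact and $\sigma<\delta$, some $\sigma$-directed closed poset of size $\delta$ makes the supercompactness of $\delta$ indestructible by $\delta$-directed closed forcing. Let $P$ be the Easton iteration of length $\kappa$ which does this, in the sense of $V_\kappa$, at each stage $\delta\in\operatorname{ran}\Lambda$. At stage $\delta$, take $\sigma$ to be the least inaccessible above $\sup(\delta\cap\operatorname{ran}\Lambda)$. The preceding forcing is small relative to $\delta$, so Laver's theorem applies.

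Write $j_0(P)=P*\dot L*\dot T$, where $\dot L$ is stage $\lambda$. Let $V'$ be an extension by $P*\dot L$.

Let $\delta\in\operatorname{ran}\Lambda$, and let $\mathbb C$ be a product as in the definition of goodness. Choose $\eta\in\operatorname{ran}\Lambda$ above $\delta$ and $|\mathbb C|$. After $P_{\eta+1}*\mathbb C$, the cardinal $\delta$ is supercompact in $V_\kappa$, so filters on $\delta$ extend as required. The rest of $P*\dot L$ is sufficiently closed to add no subsets of $\delta$ or of $P(\delta)$ over this model. Hence $\delta$ is good in $V'$.

Now force over $V'$ with $T$, and then with $j_0(L)$ below a master condition. This lifts $j_0$ to $V'$. The forcing is closed up to the least inaccessible above $\lambda$. So the normal fine measure on $P_\kappa(2^\lambda)$ derived from the lift belongs to $V'$. It concentrates on sets $x$ with $\Lambda(x\cap\kappa)=\operatorname{otp}(x\cap\lambda)$. Its ultrapower embedding is as required. ∎

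Through Section 5, $V$ is this model. Write $\lambda_\alpha=\Lambda(\alpha)$ and $\lambda_\kappa=\lambda$. These cardinals are all inaccessible.

## 3. Collapsing with a generic ultrafilter

A *block* is a pair $\delta<\delta'$ from $\{\omega\}\cup\operatorname{ran}\Lambda$. Its *coordinates* are the pairs $(\gamma,n)\in[\delta,\delta')\times\omega$. For a finite set $b$ of coordinates, put
$$\mathbb C_b=\prod_{(\gamma,n)\in b}\operatorname{Col}(\delta,\gamma).$$
We regard $\mathbb C_b$ as a complete suborder of $\mathbb C_{b'}$ when $b\subseteq b'$. Fix in $V$ a nonprincipal $\delta$-complete ultrafilter $u_\delta$ on $\delta$.

A condition in $\mathbb S(\delta,\delta')$ is a triple $(b,c,\dot u)$. Here $b$ is a finite set of coordinates, $c\in\mathbb C_b$, and $\dot u\in V_{\delta'}$ is a $\mathbb C_b$-name which the trivial condition forces to be a $\delta$-complete ultrafilter on $\delta$ extending $u_\delta$. Put $(b',c',\dot u')\le(b,c,\dot u)$ if
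$$b'\supseteq b,\qquad c'\le c,\qquad \Vdash_{\mathbb C_{b'}}\dot u\subseteq\dot u'.$$
The top condition is $(\varnothing,\varnothing,\check u_\delta)$.

Any condition can be extended to have any larger finite set of coordinates. Indeed, the additional forcing is $\delta$-closed, so the old ultrafilter generates a $\delta$-complete filter, and goodness applies. A generic filter therefore gives surjections $g_{\gamma,n}:\delta\to\gamma$. For finite $b$, their restriction $g_b$ is $\mathbb C_b$-generic. It also gives the filter base
$$U=\bigcup\{\dot u^{g_b}:(b,c,\dot u)\text{ is in the generic filter}\}.$$

Permutations of the coordinates that preserve $\gamma$ act as automorphisms of $\mathbb S(\delta,\delta')$. They permute the functions $g_{\gamma,n}$ and leave $U$ unchanged.

**Lemma 2 (amalgamation).** *Suppose $(b_0,c_0,\dot u_0)$ and $(b_1,c_1,\dot u_1)$ extend $(b,\varnothing,\dot u)$. If $b_0\cap b_1=b$ and $c_0{\restriction}b$ is compatible with $c_1{\restriction}b$, then the two conditions are compatible.*

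*Proof.* Let $g$ be any $\mathbb C_{b_0\cup b_1}$-generic, and interpret the names as $u,u_0,u_1$. We claim that every $A_0\in u_0$ meets every $A_1\in u_1$.

Suppose they are disjoint. Over $V[g_b]$, some $(d_0,d_1)$ in the generic for $\mathbb C_{b_0\setminus b}\times\mathbb C_{b_1\setminus b}$ forces $\dot A_0\cap\dot A_1=\varnothing$, where $\dot A_i$ is a name for the $i$th factor. Put
$$B=\{\alpha:\exists d\le d_0\ (d\Vdash\alpha\in\dot A_0)\}\in V[g_b].$$
Then $A_0\subseteq B$ and $A_1\cap B=\varnothing$. But one of $B$ and $\delta\setminus B$ lies in $u\subseteq u_0\cap u_1$, a contradiction.

Every sequence in $V[g]$ of fewer than $\delta$ members of $u_i$ lies in $V[g_{b_i}]$. So the sets $A_0\cap A_1$ generate a proper $\delta$-complete filter in $V[g]$. By goodness, there is a name $\dot v$ for a $\delta$-complete ultrafilter extending it. Then $(b_0\cup b_1,c_0\cup c_1,\dot v)$ is a common extension. ∎

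Let $\mathbb S$ be the finite-support product of the posets $\mathbb S(\delta,\delta')$ over all blocks.

## 4. Radin forcing

We use supercompact Radin forcing as presented by Krueger [K]; see also [HK, §2.2]. Let $D$ be the set of inaccessible $\alpha\le\kappa$ closed under $\Lambda$.

**Lemma 3.** *There are normal fine measures $W(\alpha,i)$ on $P_\alpha(\lambda_\alpha)$, for $\alpha\in D$ and $i<o(\alpha)$, such that $o(\kappa)=(2^\lambda)^+$ and the ultrapower embedding $e$ of $W(\alpha,i)$ satisfies*
$$e(\Lambda)(\alpha)=\lambda_\alpha,\qquad e(\vec W{\restriction}\alpha)(\alpha)=\langle W(\alpha,i'):i'<i\rangle .$$

*Proof.* For $\alpha<\kappa$, recursively choose such measures for as long as possible, up to length $(2^{\lambda_\alpha})^+$. At $\kappa$ use the sequence $j(\vec W{\restriction}\kappa)(\kappa)$. The displayed equations hold for it by the closure of $M$.

Suppose its length is less than $(2^\lambda)^+$. Let $W\in M$ be the measure on $P_\kappa(\lambda)$ derived from $j$, and factor $j=k\circ j_W$. The map $k$ fixes all ordinals up to $\lambda$ and all subsets of $P_\kappa(\lambda)$. It therefore fixes the measures on this set in its domain, and all ordinals below the $(2^\lambda)^+$ of its domain. So it fixes $j_W(\vec W{\restriction}\kappa)(\kappa)$. Thus $W$ continues the recursion in $M$, a contradiction. ∎

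A *point* is an $x\in P_\kappa(\lambda)$ such that $\kappa_x:=x\cap\kappa\in D$ and $\operatorname{otp}x=\lambda_{\kappa_x}$. We also allow $\lambda$ as a top point, with $\kappa_\lambda=\kappa$. Write $x\prec y$ if $x\subseteq y$ and $\operatorname{otp}x<\kappa_y$. Let $\pi_y$ be the transitive collapse of $y$.

A set $A$ of points $\prec y$ is *$y$-large* if $\{\pi_y[x]:x\in A\}$ belongs to every $W(\kappa_y,i)$. When $o(\kappa_y)=0$, only $\varnothing$ counts as $y$-large.

A condition in $\mathbb R$ is a sequence $\langle(x_0,A_0),\dots,(x_n,A_n)\rangle$, where $x_0\prec\dots\prec x_n=\lambda$, each $A_i$ is $x_i$-large, and members of $A_i$ are $\succ x_{i-1}$ when $i>0$. Its *stem* is $x_0,\dots,x_{n-1}$. One extends it by shrinking the $A_i$ and inserting finitely many pairs $(x,B)$, with $x\in A_i$ and $B\subseteq A_i$ for the appropriate $i$.

The same definition gives a forcing $\mathbb R_\alpha$ with top point $\lambda_\alpha$, for each $\alpha\in D$. We cite one theorem about it.

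**Prikry property** [K, §5]. *Given a sentence of the forcing language, every condition in $\mathbb R_\alpha$ has an extension with the same stem that decides it.*

Suppose $p$ has stem $y_1\prec\dots\prec y_k$, and put $\mu_i=\kappa_{y_i}$ and $\mu_{k+1}=\kappa$. Cutting at the stem gives
$$\mathbb R/p\cong R_1\times\dots\times R_{k+1},\tag{1}$$
where $R_i$ is isomorphic to a cone in $\mathbb R_{\mu_i}$. It is trivial if $o(\mu_i)=0$. For $i>1$, all measures used in $R_i$ are $\lambda_{\mu_{i-1}}^+$-complete. By the Prikry property, $R_i$ adds no subsets of $\lambda_{\mu_{i-1}}$.

**Lemma 4.** *$\mathbb R\times\mathbb S$ preserves the regularity of $\kappa$.*

*Proof.* We use the usual repeat point argument. Since $o(\kappa)=(2^\lambda)^+$, there is $0<\tau<o(\kappa)$ with
$$\bigcap_{i<\tau}W(\kappa,i)=\bigcap_{i<o(\kappa)}W(\kappa,i).$$
Let $e$ be the ultrapower embedding of $W(\kappa,\tau)$, and put $y=e[\lambda]$. Write $A^d$ for the top set of a condition $d$.

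Suppose $p\Vdash_{\mathbb R}\dot h:\eta\to\kappa$, where $\eta<\kappa$. For $\xi<\eta$, choose a maximal antichain $E_\xi$ below $p$ deciding $\dot h(\xi)$. Conditions with the same stem are compatible, so $|E_\xi|\le\lambda$.

Extend $e(p)$ to $q$ by inserting $(y,e[A^p])$ and shrinking the top set into every $e(A^d)$, $d\in\bigcup_\xi E_\xi$. By the choice of $\tau$, the part of $e(\mathbb R)/q$ up to $y$ is a copy of $\mathbb R/p$, via $x\mapsto e[x]$. Given $\xi$ and an extension of $q$, strengthen this part below the copy of some $d\in E_\xi$. The resulting condition extends $e(d)$.

Thus $q$ forces $\operatorname{ran}e(\dot h)\subseteq\kappa<e(\kappa)$. By elementarity, some extension of $p$ forces $\dot h$ to be bounded.

Finally, $\mathbb S$ is a finite-support product of posets of size less than $\kappa$. By the $\Delta$-system lemma, it is $\kappa$-cc in the $\mathbb R$-extension. ∎

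Let $G\subseteq\mathbb R$ be generic. Let $C$ be the set of $\kappa_x$ for $x$ in the stems of conditions in $G$, and write $x_\mu$ for the point corresponding to $\mu\in C$. For $\nu<\mu$ in $C$ we have $\lambda_\nu<\mu$. Put
$$z_{\nu\mu}=\pi_{x_\mu}[x_\nu]\subseteq\lambda_\mu .$$

The set $C$ is club in $\kappa$. It is unbounded by density. It is closed because any ordinal not among the stem cardinals can be prevented from being a limit point by shrinking the next large set.

If $o(\mu)=0$, then $\mu$ is not a limit point of $C$. If $o(\mu)>0$, then $W(\mu,0)$ is fine and concentrates on points of order $0$. So by density $\mu$ is a limit point of $C$, and $\lambda_\mu$ is the increasing union of the $z_{\nu\mu}$.

For $\mu\in C$ and $\mu\le\gamma<\lambda_\mu$, define the *trace*
$$r_{\mu,\gamma}=\{z_{\nu\mu}\cap\gamma:\nu\in C\cap\mu,\ \gamma\in z_{\nu\mu}\}.$$
Traces play the role of the restricted Prikry sequences of [AC]. A member $s$ of a trace determines its index, since $\nu=s\cap\mu$. If $\mu$ is a limit point of $C$, the trace covers $\gamma$ by at most $\mu$ sets of size less than $\mu$. Hence $|\gamma|\le\mu$ in $V[r_{\mu,\gamma}]$.

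Fix $\nu\in C\cap\mu$. If $\gamma\notin z_{\nu\mu}$, the part of $r_{\mu,\gamma}$ with indices at most $\nu$ is empty. Otherwise, putting $t=z_{\nu\mu}\cap\gamma\in V$, we have $\nu\le\operatorname{otp}t<\lambda_\nu$, and that part is
$$\{t\}\cup\{\pi_t^{-1}[s]:s\in r_{\nu,\operatorname{otp}t}\}.\tag{2}$$

**Changing stems.** Suppose $p=\langle(x_i,A_i)\rangle_{i\le n}$ and $q=\langle(x_i',A_i')\rangle_{i\le n}$ satisfy $\kappa_{x_i}=\kappa_{x_i'}$ for all $i$. Let $\sigma_i:x_i\to x_i'$ be the order isomorphism. Shrink the large sets so that $A_i'=\{\sigma_i[x]:x\in A_i\}$. Applying $\sigma_i$ throughout the $i$th segment gives an isomorphism $\mathbb R/p\to\mathbb R/q$. We call it a *stem change*.

**Lemma 5.** *If a stem change sends $G$ to $G'$, then both give the same club $C$. Each trace of either generic lies in an extension of $V$ by finitely many traces of the other.*

*Proof.* Stem changes preserve $\kappa_x$, so they preserve $C$. For the traces, use induction on $\mu$.

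Let $\nu$ be the largest stem cardinal below $\mu$. For $\beta\in C\cap(\nu,\mu)$, the points $x_\beta$ and $x_\mu$ are moved by the same order isomorphism. So $z_{\beta\mu}$ is unchanged, as is the part of $r_{\mu,\gamma}$ with indices above $\nu$. The remaining part is handled by (2) and the induction hypothesis. If there is no such $\nu$, the whole trace is unchanged. ∎

## 5. Proof of Theorem A

Let $G\times H$ be generic for $\mathbb R\times\mathbb S$. Put $\Delta=\{\omega\}\cup\{\lambda_\mu:\mu\in C\}$. A block is *active* if its ends are consecutive members of $\Delta$. For $\delta\in\Delta$, let $U_\delta$ be the filter base added by the active block with lower end $\delta$.

Let $\mathcal A$ consist of the subsets of $\kappa$ that lie in an extension of $V$ by finitely many traces and finitely many functions $g_{\gamma,n}$ from active blocks. Put
$$\mathcal U=\{(\delta,A):\delta\in\Delta,\ A\in U_\delta\}\subseteq\kappa\times\mathcal A,$$
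$$N=L\big(\operatorname{trcl}\{\mathcal A,\mathcal U\}\big).$$
Then $N\models\mathrm{ZF}$. Since $\mathcal A$ is closed under coding finite tuples, every member of $N$ is definable in $V[G\times H]$ from $\mathcal A$, $\mathcal U$, ordinals, and one member of $\mathcal A$. Both $\mathcal A$ and $\mathcal U$ are unchanged by coordinate permutations and, by Lemma 5, by stem changes.

For $\mu\in C$, let $V^{(\mu)}$ be the extension of $V$ by the part of $G$ up to $x_\mu$ and the part of $H$ on all blocks with upper end at most $\lambda_\mu$. These models increase with $\mu$. Each is an extension by a poset of size at most $2^{\lambda_\mu}$.

**Lemma 6 (capturing).** *Let $a\in\mathcal A$ and let $E\subseteq C$ be finite. There are $\mu_1<\dots<\mu_k$ in $C$ including the members of $E$, posets $Q_1,\dots,Q_{k+1}\in V$, and a $V$-generic $K_1\times\dots\times K_{k+1}$ for their product, with the following properties. Put $\delta_0=\omega$ and $\delta_i=\lambda_{\mu_i}$.*

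*(a) For $i\le k$, $|Q_i|<\delta_i$ and $K_i\in V^{(\mu_i)}$. For $i\le k+1$, $Q_i$ adds no bounded subsets of $\delta_{i-1}$.*

*(b) If $(\delta_{i-1},\delta_i)$ is active, then $U_{\delta_{i-1}}$ includes a $\delta_{i-1}$-complete ultrafilter of $V[K_i]$ that belongs to $V[K_i]$.*

*(c) Every set of ordinals definable in $V[G\times H]$ from $\mathcal A,\mathcal U,a$ and members of $V$ lies in $V[K_1\times\dots\times K_{k+1}]$.*

*(d) For $1\le m\le k$, if parameters from $V^{(\mu_m)}$ are also allowed, the set lies in the product extension $V^{(\mu_m)}[K_{m+1}\times\dots\times K_{k+1}]$.*

*Proof.* **Choosing the parameters.** Fix finitely many traces and collapsing functions witnessing $a\in\mathcal A$. Choose $p^*\in G$ whose stem cardinals $\mu_1<\dots<\mu_k$ include:

- the members of $E$;
- the first index of each of these traces;
- the $\mu\in C$ for which $\lambda_\mu$ is the upper end of the block of one of these functions.

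Factor $\mathbb R/p^*$ as in (1). For $i\le k$, the block $(\delta_{i-1},\delta_i)$ is active exactly when $o(\mu_i)=0$.

For $\gamma_i\in[\mu_i,\delta_i)$, and with $\mu_0=0$, put
$$\rho_i=\{z_{\nu\mu_i}\cap\gamma_i:\nu\in C,\ \mu_{i-1}<\nu<\mu_i\}.$$
If $\gamma<\gamma_i$, then $\rho_i$ determines the part of $r_{\mu_i,\gamma}$ with indices above $\mu_{i-1}$. Applying (2) finitely many times, we can choose the $\gamma_i$ so that all our traces lie in $V[\rho_1,\dots,\rho_k]$.

In each active block $(\delta_{i-1},\delta_i)$, choose a *base condition* $(b_i,\varnothing,\dot u_i)$ in the generic, with $b_i$ containing the coordinates of our functions from that block. In all other blocks the base condition is the top condition. We work below $p^*$ and the base conditions. The set $a$ is definable from the $\rho_i$, the $g_{b_i}$, and a member of $V$.

**Defining the posets.** Put $Q_{k+1}=R_{k+1}$. If $i\le k$ and $o(\mu_i)=0$, put $Q_i=\mathbb C_{b_i}$. Then $\dot u_i$ witnesses (b).

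Suppose $i\le k$ and $o(\mu_i)>0$. The *colour* of $p\in R_i$ is the finite sequence of sets $\pi_{x_{\mu_i}}[x]\cap\gamma_i$, for $x$ in its stem strictly below $x_{\mu_i}$. There are at most $2^{|\gamma_i|}$ colours.

Two conditions of the same colour have the same stem cardinals. After shrinking their large sets, we obtain a stem change $\sigma:R_i/p\to R_i/q$, acting as the identity on the other factors. It preserves $\rho_i$. Indeed, if two sets of ordinals agree below $\gamma_i$, an order isomorphism between them fixes that common part and sends no other element below $\gamma_i$. The other $\rho_l$ are also unchanged.

Let $Q_i$ consist of those $v$ in the Boolean completion of $R_i$ such that
$$\sigma(v\wedge p)=v\wedge q$$
for all such $\sigma:R_i/p\to R_i/q$. This is a complete subalgebra.

If $v,v'\in Q_i$ and $p\le v\wedge\neg v'$, then no condition below $v'$ has the colour of $p$. So a member of $Q_i$ is determined by the set of colours of conditions below it. Hence $|Q_i|\le2^{2^{|\gamma_i|}}<\delta_i$.

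Let the $K_i$ be the induced generics. Part (a) follows from the closure of $\mathbb C_{b_i}$ and the remarks after (1).

**Capturing.** Let $\varphi$ be a sentence about $\mathcal A$, $\mathcal U$, the $\rho_i$, the $g_{b_i}$, and ground-model parameters. Suppose a condition forces $\varphi$. We can weaken it in the following two ways, one factor at a time, and still force $\varphi$.

First, suppose its component in a block is $s=(b',c',\dot u')$, and the base condition there is $(b,\varnothing,\dot u)$. Replace $s$ by $(b,c'{\restriction}b,\dot u)$. If an extension of the weakened condition forced $\neg\varphi$, let $s''$ be its component in this block. Choose a coordinate permutation $\pi$ fixing $b$ pointwise and moving $b'\setminus b$ off the coordinates of $s''$. By Lemma 2, $\pi s$ and $s''$ are compatible. Since $\pi$ preserves the parameters of $\varphi$, this is a contradiction.

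Second, suppose $i\le k$ and $o(\mu_i)>0$, and hold all other components fixed. Let $v$ be the largest element of the completion of $R_i$ which, together with them, forces $\varphi$. The stem changes defining $Q_i$ preserve the generic extension and all parameters of $\varphi$. Thus $v\in Q_i$. Replace the $R_i$-component by $v$.

After finitely many weakenings we have a condition of $\prod_iQ_i$. If the original condition was in $G\times H$, the new one is in $\prod_iK_i$. So $\varphi$ holds exactly when some member of $\prod_iK_i$ forces it. Applying this to the sentences "$\alpha$ belongs to the defined set" proves (c).

For (d), leave $R_1,\dots,R_m$ and the blocks with upper end at most $\delta_m$ untouched. The isomorphisms used on the other factors fix their generics, so the same argument applies. ∎

**Lemma 7.** *For every $\mu\in C$, $\lambda_\mu$ is measurable in $N$.*

*Proof.* Put $\delta=\lambda_\mu$. Let $f:\delta\to\eta$ be in $N$, with $\eta<\delta$. Apply Lemma 6 to a parameter defining $f$, with $E$ containing $\mu$ and its successor in $C$. Say these are $\mu_i$ and $\mu_{i+1}$.

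By (c), $f\in V[K_1\times\dots\times K_{k+1}]$. By (a) and $(*)$, we may remove the factors with index greater than $i+1$, starting with the last. Hence
$$f\in V[K_{i+1}][K_1\times\dots\times K_i].$$
The second extension is by a poset of size less than $\delta$. By the Lévy–Solovay theorem, the ultrafilter from (b) generates a $\delta$-complete ultrafilter in it. So $f$ is constant on a member of $U_\delta$.

Now $U_\delta\in N$, and it generates a proper filter containing the cobounded sets. Taking $\eta=2$ shows that this is an ultrafilter in $N$.

Given a sequence $\langle A_\xi:\xi<\eta\rangle\in N$ of its members, with $\eta<\delta$, let $f(\alpha)$ be the least $\xi$ with $\alpha\notin A_\xi$, or $\eta$ if there is none. The value that $f$ takes on a large set must be $\eta$. So the ultrafilter is $\delta$-complete. In particular, $\delta$ is a regular cardinal in $N$. ∎

**Lemma 8.** *Every successor cardinal of $N$ below $\kappa$ is $\lambda_\mu$ for some $\mu\in C$.*

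*Proof.* Let $\beta<\kappa$ be an uncountable cardinal of $N$. Let $\mu\in C$ be least with $\beta\le\lambda_\mu$, and suppose $\beta<\lambda_\mu$.

If $\mu$ is not a limit point of $C$, there is an active block $(\delta,\lambda_\mu)$ with $\delta<\beta$. Then $g_{\beta,0}\in N$ collapses $\beta$, which is impossible.

So $\mu$ is a limit point, and $\beta\ge\mu$. If $\beta>\mu$, then $V[r_{\mu,\beta}]$ contains a collapse of $\beta$, and this collapse is coded in $\mathcal A$. Therefore $\beta=\mu=\sup_{\nu\in C\cap\mu}\lambda_\nu$. By Lemma 7, this is a limit cardinal of $N$. ∎

**Lemma 9.** *$N\cap V_\kappa^{V[G\times H]}$ is a model of ZF.*

*Proof.* Write $N_\alpha$ for the set of members of $N$ of rank less than $\alpha$. We show by induction on $\alpha<\kappa$ that $N_\alpha\subseteq V^{(\mu)}$ for some $\mu\in C$. Limit stages follow from Lemma 4.

Suppose $N_\alpha\subseteq V^{(\mu)}$. Since $\kappa$ is inaccessible in $V^{(\mu)}$, that model has an enumeration $e$, of some length $\eta<\kappa$, of its sets of rank less than $\alpha$. Fix $\nu\in C$ above $\mu$ and $\eta$. Note that $2^{\lambda_\mu}<\nu$ in $V$.

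Given $X\in N_{\alpha+1}$, apply Lemma 6 to a parameter defining $X$, with $E=\{\mu,\nu\}$. Say $\mu=\mu_m$ and $\nu=\mu_l$. By (d),
$$e^{-1}[X]\in V^{(\mu)}[K_{m+1}\times\dots\times K_{k+1}].$$
By (a) and $(*)$, the factors with index greater than $l$ can be removed. So $X\in V^{(\nu)}$. Since $\nu$ did not depend on $X$, this completes the induction.

It follows that each $N_\alpha$, $\alpha<\kappa$, has size less than $\kappa$ in $V[G\times H]$, where $\kappa$ is regular. Hence $N_\kappa$ satisfies Replacement. The other axioms hold because $N\models\mathrm{ZF}$ and $\kappa>\omega$ is a limit ordinal. ∎

The ultrafilters of Lemma 7 belong to $N_\kappa$, and $N_\kappa$ has the same cardinals below $\kappa$ as $N$. By Lemmas 7–9, $N_\kappa$ satisfies ZF + "every successor cardinal is measurable". This proves Theorem A. ∎

## 6. Proof of Theorem B

Now let $V\models\mathrm{ZFC}$ have supercompact cardinals $\kappa_0<\kappa_1<\cdots$, with supremum $\kappa_\omega$.

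### The model

Run Laver's construction [L] below $\kappa_0$, and then successively on the intervals $(\kappa_{n-1},\kappa_n)$. This gives Easton iterations $\mathbb L_n\subseteq V_{\kappa_n}$ of length $\kappa_n$, with proper initial segments in $V_{\kappa_n}$, having the following properties.

- For $m\ge n$, $\mathbb L_m$ is $\mathbb L_n$ followed by $\kappa_n$-directed closed forcing.
- Suppose $\dot R$ is an $\mathbb L_n$-name for a $\kappa_n$-directed closed poset and $\chi$ is a sufficiently large cardinal. Then there is $j:V\to M$ with critical point $\kappa_n$, $j(\kappa_n)>\chi$ and ${}^\chi M\subseteq M$, such that $j(\mathbb L_n)$ factors as $\mathbb L_n*\dot R*\dot E$, with $\dot E$ forced to be $\chi^+$-closed.

For $\omega\le\gamma<\kappa_\omega$, define
$$P_\gamma=\begin{cases}\operatorname{Col}(\omega,\gamma)&\text{if }\gamma<\kappa_0,\\ \mathbb L_m*\dot{\operatorname{Col}}(\kappa_m,\gamma)&\text{if }\kappa_m\le\gamma<\kappa_{m+1}.\end{cases}$$

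Put $I=[\omega,\kappa_\omega)\times\kappa_0$, and call $\gamma$ the *type* of $(\gamma,\xi)\in I$. Call a set *small* if it has size less than $\kappa_0$ in $V$. Let $\mathbb Q$ consist of the functions $p$ with small domain contained in $I$ and with $p(\gamma,\xi)\in P_\gamma$, ordered coordinatewise. Let $\mathbb Q_b$ consist of those with domain contained in $b$.

Use the group of type-preserving permutations of $I$, with the filter generated by the pointwise stabilizers of small sets. Let $G$ be generic, and let $N$ be the resulting symmetric extension.

Suppose $p$ forces a statement whose names are supported by $b$. Then so does $p{\restriction}b$. Indeed, a permutation fixing $b$ makes $p$ compatible with any given extension of $p{\restriction}b$. Consequently, every subset of $V$ in $N$ lies in $V[G\cap\mathbb Q_b]$ for some small $b$.

### The measures

Fix $\kappa=\kappa_n$ and $\theta\ge\kappa$, and put $Z=P_\kappa(\theta)^V$. Let $\mathcal N$ be the set of nice $\mathbb Q_b$-names, for small $b$, for subsets of $Z$ and for functions $Z\to\theta$. Take a sufficiently large $\chi\ge|\mathbb Q\times\mathcal N|$.

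For $\gamma\ge\kappa$, write $P_\gamma=\mathbb L_n*\dot R_\gamma$. Choose $j$ as above for the lottery sum of the $\dot R_\gamma$, that is, their disjoint union with a top element added.

Below the condition selecting the summand $\gamma$, the poset $j(P_\gamma)$ factors as $P_\gamma*\dot E*j(\dot R_\gamma)$. The pointwise image of the $R_\gamma$-generic is directed and has size less than $j(\kappa)$. Let $\dot m_\gamma$ name a lower bound for it, and put
$$\dot T_\gamma=\dot E*\big(j(\dot R_\gamma)/\dot m_\gamma\big).$$
Then $\dot T_\gamma$ is forced to be $\chi^+$-closed. We identify $P_\gamma*\dot T_\gamma$ with a dense part of a cone in $j(P_\gamma)$, so that $(p,\dot t)\le j(p)$ always holds. For $\gamma<\kappa$, the same is true with $\dot T_\gamma$ trivial.

A *term* is a sequence $t=\langle t_\gamma\rangle$, where $t_\gamma\in M$ is a $P_\gamma$-name for a member of $\dot T_\gamma$. Put $t'\le t$ if $\Vdash t'_\gamma\le t_\gamma$ for every $\gamma$. This order is $\chi^+$-closed.

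For $p\in\mathbb Q$, define $p^t\in j(\mathbb Q)$, with domain $j[\operatorname{dom}p]$, by
$$p^t(j(i))=(p(i),t_\gamma)\quad\text{when $i$ has type $\gamma$}.$$
The map $p\mapsto p^t$ preserves order, and for every permutation $\pi$ in our group,
$$p^t\le j(p),\qquad(\pi p)^t=j(\pi)(p^t).\tag{3}$$

**Lemma 10.** *There is a term $t$ such that, for every function name $\dot f\in\mathcal N$, the set of $q$ for which $q^t$ decides $j(\dot f)(j[\theta])$ over $M$ is dense in $\mathbb Q$.*

*Proof.* Strengthening a term preserves decisions. By $\chi^+$-closure, it suffices to handle one pair $(p,\dot f)$ below a given term $t$.

Extend $p$ so that $\dot f$ is a $\mathbb Q_b$-name, where $b=\operatorname{dom}p$. We can also make the $p(i)$ of each fixed type $\gamma\ge\kappa$ pairwise incompatible in $P_\gamma$. To do this, first decide bounds on the domains of their collapse parts. Since $b$ is small, some argument lies above all these bounds. Assign distinct values to the collapsing functions at that argument.

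Since $j(b)=j[b]$, there is an extension of $p^t$ in $j(\mathbb Q_b)$ deciding the value, with components $(q(i),s_i)$ for $i\in b$. For each $\gamma\ge\kappa$, the $q(i)$ of type $\gamma$ form an antichain. Let $t'_\gamma$ be equal to $s_i$ below $q(i)$, and to $t_\gamma$ elsewhere. Then $t'\le t$, $q\le p$, and $q^{t'}$ is equivalent to the deciding condition. ∎

Fix this $t$ and define
$$\dot U=\{(\dot A,p):\dot A\in\mathcal N\text{ names a subset of }Z,\ \ p^t\Vdash j[\theta]\in j(\dot A)\}.$$
By (3), every permutation in our group fixes $\dot U$. Hence $U=\dot U^G\in N$.

The conditions $p^t$, $p\in G$, generate a filter on $j(\mathbb Q)$ that includes $j[G]$. Any true inclusion $\dot A^G\cap\dot B^G\subseteq\dot C^G$ is forced by some $p\in G$, and its $j$-image is then forced by $p^t$. It follows that membership in $U$ does not depend on the choice of name, and that $U$ is a proper filter on $Z$ in $N$. It is fine, because $j(\xi)\in j[\theta]$ for every $\xi<\theta$.

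Let $f:Z\to\theta$ be in $N$. Suppose either that its range is bounded below $\kappa$, or that $f(x)\in x$ for all nonempty $x$. Choose a name $\dot f\in\mathcal N$ and a condition $p\in G$ forcing this, such that $p^t$ decides $j(\dot f)(j[\theta])$. In either case the value is $j(\xi)$ for some $\xi$. Thus $f^{-1}\{\xi\}\in U$.

So $U$ is a $\kappa$-complete normal ultrafilter in $N$. It generates such an ultrafilter on $P_\kappa(\theta)^N\supseteq Z$. Taking $\theta=\kappa$ and projecting by $x\mapsto\sup x$ shows that $\kappa$ is measurable in $N$, and hence a cardinal.

The coordinates of type $\gamma$ make $\gamma$ countable if $\gamma<\kappa_0$, and give it size $\kappa_m$ if $\kappa_m\le\gamma<\kappa_{m+1}$. Therefore $\kappa_n=\aleph_{n+1}^N$, and each $\kappa_n$ is supercompact in $N$.

### Dependent choice

Split each $P_\gamma$ into a *lower part* and a $\kappa_0$-closed *upper part*. The lower part is all of $P_\gamma$ if $\gamma<\kappa_0$, and is $\mathbb L_0$ otherwise.

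Write $q\le^*p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and, at each coordinate of $p$, the lower parts agree and the trivial condition forces the upper part of $q$ to extend that of $p$. This order is $\kappa_0$-closed.

For small $b$, the product of the lower parts over $b$ is $\kappa_0$-cc. To see this, take conditions $a_\alpha$, $\alpha<\kappa_0$. For inaccessible $\alpha>|b|$, the union of the $\mathbb L_0$-supports of $a_\alpha$ has bounded intersection with $\alpha$. By Fodor's lemma and counting, stationarily many $a_\alpha$ have the same restrictions below $\alpha$ and the same components of types below $\kappa_0$. Two of these with sufficiently distant indices are compatible.

**Lemma 11.** *Suppose $p$ forces $N\models\exists z\,\varphi(z)$, where $\varphi$ has hereditarily symmetric parameters. There are $q\le^*p$ and a small set $Y$ of hereditarily symmetric names such that $q$ forces some member of $Y$ to be a witness.*

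*Proof.* We may assume that $b=\operatorname{dom}p$ supports the parameters. Let $D$ consist of the restrictions $r{\restriction}b$ of conditions $r\le p$ that force a particular hereditarily symmetric name to be a witness. Then $D$ is dense below $p$ in $\mathbb Q_b$.

Starting with $p$, construct a $\le^*$-decreasing sequence of conditions $p_\xi$ with domain $b$, taking lower bounds at limits. At stage $\xi$, choose $d_\xi\le p_\xi$ in $D$ whose lower part is incompatible with those of all earlier $d_\zeta$, if possible. At each coordinate, let the upper part of $p_{\xi+1}$ equal that of $d_\xi$ below the lower part of $d_\xi$, and that of $p_\xi$ elsewhere.

By the chain condition, the construction stops at some $\eta<\kappa_0$. The lower parts of the $d_\xi$ then form a maximal antichain below the lower part of $p$. So $\{d_\xi:\xi<\eta\}$ is predense below $p_\eta$.

Choose $r_\xi$ and a name $\sigma_\xi$ witnessing $d_\xi\in D$. Applying permutations that fix $b$, make the sets $\operatorname{dom}r_\xi\setminus b$ pairwise disjoint. Put
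$$q=p_\eta\cup\bigcup_{\xi<\eta}r_\xi{\restriction}(I\setminus b),\qquad Y=\{\sigma_\xi:\xi<\eta\}.$$
Every generic containing $q$ contains some $d_\xi$, and hence contains $r_\xi$. ∎

Suppose $p$ forces that $S\in N$ is a relation on a nonempty set $X\in N$, and that every element of $X$ has an $S$-successor. Use Lemma 11 to obtain a small set of names, one of which is forced to denote a member of $X$.

Now perform $\omega$ rounds. In each round, for each name $\tau$ obtained so far, apply Lemma 11 to the formula
$$z\in X\wedge(\tau\in X\rightarrow\tau\mathrel S z).$$
Take $\le^*$-lower bounds at limits. We obtain $q\le p$ and a small set $Y$ of names such that $q$ forces the following: the values of names in $Y$ that lie in $X$ form a nonempty set, each of whose elements has an $S$-successor in that set.

The names in $Y$ have a common small support, so this set is well-orderable in $N$. Taking least successors gives an infinite $S$-chain in $N$. Such conditions $q$ are dense below $p$, so $N\models\mathrm{DC}$. This proves Theorem B. ∎
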